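\documentclass[11pt]{article}
\usepackage[letterpaper,margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\OPT}{\mathrm{OPT}}
\renewcommand{\paragraph}[1]{\medskip\noindent\textbf{#1}:}

\title{Fully Dynamic Load Balancing\\ via Short Augmenting Paths and Degree Splitting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \emph{fully dynamic load balancing}, unit jobs arrive and depart, and each job can run only on its own set of machines. The goal is to keep the maximum load within a constant factor of the optimum while moving few jobs. Since the 1990s, the best bound has been $O(\log n)$ amortized moves per update, whereas $O(1)$ moves suffice if jobs never depart. We show that the true cost is neither logarithmic nor constant.
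\begin{itemize}
\item We give an $O(1)$-competitive randomized algorithm with $\poly(\log\log n)$ expected amortized moves per update. This improves exponentially on Awerbuch et al.\ [SODA'94] and Westbrook [ESA'95]. If jobs may be divided among machines, the algorithm is deterministic and the bound is $O((\log\log n)^4)$.
\item We prove that every $O(1)$-competitive algorithm makes $\Omega(\log\log\log n)$ amortized moves per update, even if it knows the future. With $O(1)$ moves per update, the competitive ratio must be $(\log\log n)^{\Omega(1)}$.
\end{itemize}
\end{abstract}

\section{Introduction \& Related Work}

Assigning jobs to machines is one of the basic online problems, and its difficulty depends on whether decisions can be revised. If jobs may depart but may not be moved, the competitive ratio is polynomial in the number of machines~\cite{ABK94}. Phillips and Westbrook~\cite{PW98} showed that a few moves help enormously. This paper concerns the number of moves needed for a constant ratio.

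\begin{framed}
\noindent\textbf{Fully Dynamic Load Balancing:} Initially there are no jobs. Each \emph{update} adds a unit job, with a nonempty set of \emph{permitted} machines, or removes a job. After each update, every present job must be assigned to a permitted machine.
\end{framed}

The \emph{load} of a machine is its number of jobs, and $\OPT$ is the smallest possible maximum load for the jobs now present. An algorithm is \emph{$c$-competitive} if all loads are at most $c\cdot\OPT$ after every update. It has \emph{recourse} $f$ if it moves jobs between machines at most $fU$ times during the first $U$ updates, for every $U$. Departure times are not announced. Throughout, $n$ is a known upper bound on the number of machines and on the number of jobs present at any one time. Logarithms are binary.

\subsection{Load Balancing with Sublogarithmic Recourse}

Phillips and Westbrook~\cite{PW98} obtained ratio $O(\log n)$ with constant recourse. Awerbuch, Azar, Plotkin, and Waarts~\cite{AAPW01} obtained a constant ratio with recourse $O(\log n)$ when the optimal load is at least logarithmic, and Westbrook~\cite{Wes00} did so without this assumption. To our knowledge, these bounds have not been improved since. Our main result removes the logarithmic barrier.

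\begin{theorem}\label{thm:main}
Fully dynamic load balancing has a randomized online $O(1)$-competitive algorithm with expected recourse $\poly(\log\log n)$.
\end{theorem}

The load bound holds with probability one. The expectation is over the algorithm's coins, for any fixed update sequence.

Randomness is used only for rounding. A \emph{fractional assignment} gives each job a probability distribution on its permitted machines. The load of a machine is then its total mass, and moving mass $x$ counts as $x$ moves.

\begin{theorem}\label{thm:frac}
For fractional assignments, there is a deterministic online $O(1)$-competitive algorithm with recourse $O((\log\log n)^4)$.
\end{theorem}

\subsection{Load Balancing with Constant Recourse}

When jobs only arrive, Gupta, Kumar, and Stein~\cite{GKS14} achieve a constant ratio and constant recourse together. Departures make this impossible, even offline.

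\begin{theorem}\label{thm:lower}
For every integer $c\ge1$ and every sufficiently large $n$, there is an update sequence with $\OPT\le1$ throughout on which any sequence of assignments with loads at most $c$, even a fractional one, makes at least
\[
\frac{\log\log\log n}{4\log(4c+1)}-O(1)
\]
moves per update on average.
\end{theorem}

In particular, constant recourse forces the ratio to be $(\log\log n)^{\Omega(1)}$. Our two bounds do not match: for a constant ratio, they place the optimal recourse between $\Omega(\log\log\log n)$ and $\poly(\log\log n)$.

\subsection{Other Related Work}

\paragraph{Related Work on Orientations}
If every job has two permitted machines, then jobs are edges and an assignment is a low out-degree orientation. Brodal and Fagerberg~\cite{BF99} gave an algorithm with recourse $O(\log n)$ for this case. They also showed that it is within constant factors of any offline strategy, so better offline strategies improve its analysis~\cite{Kow07,HTZ14}. The logarithmic barrier for orientations fell very recently: see Hiken and Wein~\cite{HW26}, the $O(\log\log n)$ bound of~\cite{LL26}, and the further improvement in~\cite{IL26}.

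The reduction from online to offline relies on there being two choices. An edge that leaves the wrong endpoint reaches the right one. A job with many permitted machines must search for the right one, and the general method for doing so loses a logarithmic factor~\cite{BBLS23}. Avoiding that loss is our main task.

\paragraph{Related Work on Arrivals Only}
Without departures, small recourse is also known for all $p$-norms of the loads~\cite{BKPPS17} and for unrelated machines~\cite{KLS23}.

\paragraph{Related Work on Degree Splitting}
We take our two tools from the distributed algorithms of Ghaffari and Su~\cite{GS17}. They balance degrees along augmenting paths, which are short because slack makes the search grow exponentially. They then halve degrees recursively, with errors small enough to add up to little. Repeated halving has also been used to round dynamic fractional matchings~\cite{BK21}. Dynamic splitting appears in~\cite{GP26}, and dynamic resampling in~\cite{GP26,HMRST26}.

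\subsection{Our Method in a Nutshell}

If a search for augmenting paths is cut off at length $O(\log\log n)$, the growth argument of~\cite{GS17} shows that only a $1/\poly\log n$ fraction of the jobs remain unassigned. This loss is affordable if each job takes part in only $\poly\log n$ such computations. We arrange for that to happen twice, once in the algorithm and once in its analysis.

An overloaded machine raises an \emph{alarm}, and the jobs on it pay for the alarm. Alarms play the role of the resets in~\cite{BF99,KS18}. We give the jobs a strategy whose total cost is $O(1)$ per alarm plus $\poly(\log\log n)$ per update, wherever the alarms are raised. If the overload threshold is a large enough constant, each alarm collects more than the first term allows, so alarms must be rare.

The strategy leaves a job alone while it has little competition. Once competition appears, the job joins a fixed group, which is rebalanced only $O(\log n)$ times. If its machine raises too many alarms between two rebalancings, the job temporarily searches among $O(\log n)$ machines taken from past optimal assignments. This gives a fractional assignment, which we round by recursive degree splitting.

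\section{Short Augmenting Paths and a Charging Lemma}\label{sec:paths}

In this section, we record the growth argument and derive from it the counting lemma behind our analysis.

\subsection{Short Augmenting Paths}

Let $X$ be a set of jobs that can be assigned with at most $c(i)$ jobs on each machine $i$, where the $c(i)$ are nonnegative integers. Consider a partial assignment with at most $2c(i)$ jobs on each $i$. In an \emph{augmenting path}, an unassigned job takes a permitted machine, a job of that machine moves to another permitted machine, and so on, until a machine $i$ with fewer than $2c(i)$ jobs is reached. The \emph{length} of the path is its number of jobs.

\begin{lemma}\label{lem:paths}
If there is no augmenting path of length at most $k$, then at most $2^{-k}|X|$ jobs are unassigned.
\end{lemma}
\begin{proof}
Let $X_0$ be the unassigned jobs. For $r\ge1$, let $M_r$ be the machines permitted for some job of $X_{r-1}$, and let $X_r$ consist of $X_0$ and the jobs on $M_r$. For $r\le k$, each $i\in M_r$ holds $2c(i)$ jobs. Since $X_{r-1}$ fits on $M_r$ with capacities $c$, we have
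$|X_r|\ge2\sum_{i\in M_r}c(i)\ge2|X_{r-1}|$. Hence $|X|\ge2^k|X_0|$.
\end{proof}

\subsection{The Charging Lemma}

\paragraph{The Basic Case}
Until the end of Section~\ref{sec:round}, we assume that $\OPT\le1$ at all times and that there are $U<T=2^\ell$ updates, where $\ell$ exceeds a sufficiently large constant. We call this the \emph{basic case}. Put
\[
\lambda=\lceil\log\ell\rceil,\qquad L=\ell^2.
\]
Time consists of \emph{slots} $0,\dots,T-1$. Slot $0$ is empty. Slot $t\ge1$ begins with the $t$-th update and continues with a sequence of \emph{alarms}, each raised at one machine. A job is present in slot $t$ if it is present after that update.

We replace each job by $L$ \emph{particles} with the same permitted machines. For each slot $t$, we compute an assignment $\sigma_t$ of the present particles with at most $L$ on each machine. A \emph{window} is a set of slots of the form $[a2^h,(a+1)2^h)$. Under inclusion, the windows form a binary tree with $\ell+1$ levels.

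\begin{definition}[Stints and Trials]
A \emph{forward stint} of a particle $p$ consists of a window $I$ and a prefix of $I$ throughout which $p$ is present. Its \emph{list} at a slot $t$ of this prefix is
\[
\{\sigma_{\min J}(p): J\text{ is a window with }t\in J\subseteq I\}.
\]
A \emph{backward stint} is defined in the same way, with a suffix of $I$ and with $\max J$. A \emph{trial} is an interval of the execution contained in one stint. It may begin or end inside a slot.
\end{definition}

Each list consists of at most $\ell+1$ permitted machines. The next lemma limits how often all of them can raise many alarms.

\begin{lemma}\label{lem:charge}
Consider an execution with $N$ alarms, a family of $s$ stints that are all forward or all backward, and $r$ trials in these stints. Suppose that the stints of each particle are disjoint and that its trials do not overlap. Let $1\le K\le\ell$ be an integer. Then each trial can be given a \emph{witness}, chosen from the list at its first slot, such that:
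\begin{enumerate}
\item[(i)] for each slot $t$ and machine $i$, at most $3L$ particles have a trial that starts in $t$ and has witness $i$;
\item[(ii)] the number of trials during which the witness raises at least $K$ alarms is at most
\[
3LN/K+10\lambda s+r/10.
\]
\end{enumerate}
\end{lemma}

The proof builds an offline assignment by recursion on windows, as in~\cite{Kow07,HTZ14}, but only at the few slots that matter to each trial.

\begin{proof}
We treat forward stints; for backward stints, replace $\min J$ by $\max J$. For each trial, \emph{mark} its first slot in its stint. For each machine on the list at that slot, also mark the slots of its first $K$ alarms in the trial, or of all of them if there are fewer. This makes at most $(1+K(\ell+1))r\le2\ell^2r$ marks.

For a window $J$, let $X_J$ be the stints that have a mark in $J$ and whose window contains $J$. Then $\sum_J|X_J|\le4\ell^3r$. Regard a stint in $X_J$, with particle $p$ and window $I$, as a job permitted on the machines $\sigma_{\min J'}(p)$ with $J\subseteq J'\subseteq I$. Every stint in $X_J$ contains the slot $\min J$. Hence these stints belong to distinct particles, and $\sigma_{\min J}$ assigns them with loads at most $L$.

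From the root downwards, we construct a partial assignment $\varphi_J$ of $X_J$ with loads at most $2L$. Start from the parent's assignment restricted to $X_J$, or from the empty assignment at the root. This is valid because permitted sets only grow downwards. Then augment along paths of length at most $5\lambda$ until none remains.

Let $u$ be the number of stints left unassigned, summed over all windows. Lemma~\ref{lem:paths} gives $u\le4r/\ell^2$. Each augmentation at $J$ assigns a stint that has window $J$ or was unassigned at the parent. So there are at most $s+2u$ augmentations, and in total the value of a stint differs between a window and its parent at most $5\lambda(s+2u)$ times.

At a mark $t$, give the stint its machine under $\varphi_{\{t\}}$, or $\sigma_t(p)$ if it has none. This machine is on its list, and each machine is given to at most $3L$ particles in any slot. The witness of a trial is the machine given at its first slot. This proves (i).

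Call two consecutive marks of a stint a \emph{switch} if they are given different machines. For a switch, either the stint is unassigned at one of the two leaves, or its value changes on the tree path between them. For a fixed stint, each leaf and each tree edge belongs to at most two such paths. So the number of switches is at most
\[
2u+10\lambda(s+2u)\le10\lambda s+r/10.
\]
Two trials of a particle share at most one slot, so each switch lies within the slots of at most one trial.

Finally, take a trial without a switch whose witness raises at least $K$ alarms. Its particle is given the witness in the slots of the first $K$ of these alarms. Charge these alarms. Each alarm is charged by at most $3L$ particles, and at most once by each. Thus there are at most $3LN/K$ such trials, which proves (ii).
\end{proof}

\section{Fractional Load Balancing via Alarms}\label{sec:frac}

In this section, we prove Theorem~\ref{thm:frac} for the basic case.

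\begin{theorem}\label{thm:basicfrac}
There are an absolute constant $C$ and a deterministic online algorithm for the basic case that maintains a fractional assignment with loads at most $C$ and makes $O(\lambda^4U)$ moves.
\end{theorem}

\subsection{The Algorithm}

Each particle has unit mass, and the distribution of a job is the average of those of its particles. We therefore need particle loads at most $CL$. Set
\[
Q=8\lambda,\qquad B=\lambda^2.
\]
The life of a particle is divided into \emph{phases}. In a phase, the particle first \emph{waits} on one machine and then joins a \emph{group}. In the group it is either \emph{seated} on one machine or \emph{roaming}. We describe these parts in turn.

\paragraph{Waiting}
A phase that begins in slot $t$ has \emph{date} $x=t-1$. A machine is \emph{crowded} in a window $W$ if at least $\ell$ phases with dates in $W$ have so far chosen to wait on it. It is then also crowded in every window containing $W$.

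The \emph{home} of a new phase is the smallest window containing $x$ in which all its permitted machines are crowded. If the home is $\{x\}$, the particle does not wait. If the home is larger, the particle waits until the home ends, on a permitted machine that is not crowded in the child of the home containing $x$. If there is no home, it waits until it departs, on a permitted machine that is not crowded in the root window.

\paragraph{Groups}
When a window $W$ ends, the present particles with home $W$ form a group. No particle joins this group later. The slots after $W$ are partitioned into at most $\ell$ windows, namely the right siblings of $W$ and of its ancestors. We call these the \emph{steps} of the group.

For each machine $i$ permitted for one of its initial members, the group keeps its own \emph{level} $q_i$ and \emph{price} $\pi_i$, both initially $0$. The \emph{weight} of $i$ is
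\[
w_i=2^{\,q_i-\pi_i}.
\]
The level of a particle is the smallest level of its permitted machines, and the machines attaining this level are \emph{usable} for it. The group keeps a partial assignment of its particles to usable machines, called their \emph{seats}. At the start of every step it is \emph{refreshed} as follows.
\begin{enumerate}
\item[(a)] If machine $i$ raised $a_i$ alarms in the previous step of the group, increase $\pi_i$ by $\delta_i=\min(a_i/B,1)$. Cancel just enough seats to leave at most $2\lfloor w_i\rfloor$ on each machine $i$.
\item[(b)] While there is a set $X$ of particles of a common level below $Q$ whose usable machines satisfy $\sum_i\lfloor w_i\rfloor<|X|$, \emph{promote} $X$: increase the level of each of these machines by one and cancel their seats. Particles that reach level $Q$ \emph{finish} their phase and leave the group.
\item[(c)] By Hall's theorem, the remaining particles fit on usable machines with capacities $c(i)=\lfloor w_i\rfloor$. Extend the seating, with at most $2c(i)$ seats per machine, until it has no augmenting path of length at most $\lambda$.
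\end{enumerate}
For Hall's condition it suffices to consider sets of one level, since particles of different levels have disjoint usable sets. Doubling capacities on a violated set resembles the congestion balancing of~\cite{BGS20}.

No phase finishes at the first refresh of a group. All prices are then zero, and the group fits on its permitted machines with loads $L$. If machines at level $q$ are raised, they can be filled to capacity $2^q$ by particles of $X$ that have no permitted machine of lower level; we make this hold by always promoting an inclusion-minimal violating set $X$. Each particle is promoted at most once from level $q$. Thus, if $m>0$ machines had level above $q$, at least $2^qm$ particles would have all their permitted machines among these $m$. This forces $2^q\le L$, whereas $2^{Q-1}>L$.

\paragraph{Roaming}
During a step, a seated particle stays on its seat until that machine has raised $B$ alarms in the step. It then roams for the rest of the step, though the group keeps its seat on record. A particle without a seat roams for the whole step.

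A particle that roams in step $I$ has been present since the first slot of $I$. Its presence in $I$ is therefore a forward stint, whose lists can be computed online. Roaming proceeds in \emph{rounds}. At the start of a round, the particle fixes its current list. It spreads its mass over that list in proportion to $2^{-b_i}$, where $b_i$ is the number of alarms of $i$ in this round. The round is \emph{complete} when every $b_i$ on the list is at least $\lambda$, and a new round then starts. This is the standard exponential-weights rule~\cite{BB00}.

\begin{framed}
\noindent\textbf{Algorithm 1: Processing Slot $t$}
\begin{enumerate}
\item Apply the update, discard departed particles, and compute $\sigma_t$.
\item Refresh every group whose step ended with slot $t-1$.
\item One at a time, start a phase for every particle that just arrived or just finished a phase.
\item For every window ending with slot $t-1$, form its group and refresh it.
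\item While some machine has load above $CL$, raise an alarm there and let the particles react.
\end{enumerate}
\end{framed}

\subsection{The Analysis}

At an alarm, each particle \emph{pays} the mass that it has on that machine before reacting. The \emph{cost} of an execution is the total payment plus the total mass moved.

Fix a finite prefix of the execution, possibly ending inside a slot. Let it contain $U$ updates, $N$ alarms, and $\Phi$ phases. For the analysis, we cut all lives and steps at the end of this prefix, and apply the price increases for the steps so cut. No constant hidden in $O(\cdot)$ below depends on $C$.

\begin{lemma}\label{lem:wait}
At every alarm, at most $L$ particles are waiting on any one machine.
\end{lemma}
\begin{proof}
Suppose that a particle with date $x$ waits on $i$ at an alarm in slot $t>x$. Let $V$ be the smallest window containing $x$ and $t$, and let $V'$ be its left child. The home, if there is one, contains $V$. So $i$ was not crowded in $V'$ when the particle chose it. At most $\ell$ phases with dates in $V'$ can have made such a choice. For a given $t$, there are at most $\ell$ possible windows $V'$.
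\end{proof}

For a group $g$ with $J_g$ initial particles and $M_g$ machines, put $Z_g=2Q(J_g+M_g)$. Every machine of the group is crowded in the window that formed it, and each date lies in $\ell+1$ windows. Hence $\sum_gM_g\le(\ell+1)\Phi/\ell\le2\Phi$, and
\begin{equation}\label{eq:Z}
\sum_gZ_g\le6Q\Phi.
\end{equation}
This is the purpose of waiting: in total, the groups have only $O(1)$ machines per phase, however large the permitted sets are.

\begin{lemma}\label{lem:group}
The following hold for every group $g$.
\begin{enumerate}
\item[(i)] Its particles pay at most $4BZ_g$ while on their seats.
\item[(ii)] There are at most $5Z_g$ pairs of a particle and a step in which it roams.
\item[(iii)] Particles receive a new seat at most $5\lambda Z_g$ times.
\item[(iv)] At most $2^{-Q/2}Z_g$ machines ever have weight at least $2^{Q/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the sums $\sum_iw_i$ and $\sum_i\lfloor w_i\rfloor$. Both start at $M_g$, and they increase only at promotions. Promoting $X$ doubles the weights on a set $R$ of machines, so each sum grows by at most
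\[
\sum_{i\in R}(\lfloor w_i\rfloor+1)<|X|+|R|.
\]
Each particle belongs to $X$ at most $Q$ times, and each machine belongs to $R$ at most $Q$ times. Thus, for either sum, the initial value plus the total increase is at most $Z_g$. This gives (iv). It also bounds the total decrease of either sum by $Z_g$.

In one step, at most $2w_i$ particles are seated on $i$, and each pays at most $B\delta_i$ there. Afterwards, $w_i$ drops by $w_i(1-2^{-\delta_i})\ge w_i\delta_i/2$. Summing gives (i).

If the particles seated on $i$ start roaming, then $\delta_i=1$ and the weight drops by $w_i/2$. This accounts for at most $4Z_g$ pairs in (ii). By Lemma~\ref{lem:paths}, each of the at most $\ell$ refreshes leaves at most $J_g/\ell$ particles without a seat. This accounts for at most $J_g\le Z_g$ further pairs.

The seats cancelled in (a) number at most twice the total decrease of $\sum_i\lfloor w_i\rfloor$. Those cancelled in (b) number at most twice the total increase of $\sum_iw_i$. So there are at most $J_g+4Z_g\le5Z_g$ augmentations, each involving at most $\lambda$ particles. This gives (iii).
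\end{proof}

\begin{lemma}\label{lem:cost}
The cost is $O(LN+\lambda^3\Phi)$.
\end{lemma}
\begin{proof}
First consider one round. The sum of $2^{-b_i}$ over the list starts at no more than $\ell+1$ and never falls below $2^{-\lambda}$. An alarm at which the particle pays $x$ multiplies this sum by $1-x/2$ and moves at most $x$ mass. Hence the round costs $O(\lambda)$, including the moves into and out of it.

By Lemma~\ref{lem:group}(ii) and~\eqref{eq:Z}, roaming occurs in $s\le30Q\Phi$ stints. Those of one particle are disjoint, since phases finish only between steps. Apply Lemma~\ref{lem:charge} with $K=\lambda$, taking the $r$ complete rounds as trials. Every witness raises at least $\lambda$ alarms, so $r=O(LN/\lambda+\lambda s)$. Each stint has at most one incomplete round. Roaming therefore costs
\[
O(\lambda(r+s))=O(LN+\lambda^3\Phi).
\]
Waiting costs at most $LN+\Phi$ by Lemma~\ref{lem:wait}. Payments on seats and moves to new seats cost $O(BQ\Phi)=O(\lambda^3\Phi)$ by Lemma~\ref{lem:group} and~\eqref{eq:Z}.
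\end{proof}

It remains to show that phases seldom finish. Here we use the offline side of Lemma~\ref{lem:charge}: the witnesses may depend on the future.

\begin{lemma}\label{lem:phases}
We have $\Phi=O(LN/\lambda^3+\lambda LU)$.
\end{lemma}
\begin{proof}
There are $P\le LU$ particles. Split the life of each at the middle of the smallest window containing it. This gives a backward stint in the left child and a forward stint in the right child. A life of one slot is a single forward stint.

Discard the unfinished phases and the phases whose time in a group crosses the split. At most $2P$ phases are discarded. For every other phase, take its time in the group as a trial. Apply Lemma~\ref{lem:charge} to the forward and backward stints separately, with $K=BQ/2=4\lambda^3\le\ell$. The number of trials whose witness raises at least $K$ alarms is at most
\[
6LN/K+20\lambda P+\Phi/10.
\]

In any other trial, the witness has price below $Q/2$ when the phase finishes. It then has level $Q$, as does every permitted machine of the particle. So its weight exceeds $2^{Q/2}$. All trials of one group start in the same slot, and hence each machine is the witness of at most $6L$ of them. By Lemma~\ref{lem:group}(iv) and~\eqref{eq:Z}, the number of these trials is at most
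\[
6L\cdot2^{-Q/2}\cdot6Q\Phi\le288\lambda\Phi/\ell^2\le\Phi/10.
\]
Altogether, $\Phi\le2P+6LN/K+20\lambda P+\Phi/5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:basicfrac}]
By Lemmas~\ref{lem:cost} and~\ref{lem:phases}, the cost is at most $c_0(LN+\lambda^4LU)$ for an absolute constant $c_0$. Choose $C=2c_0$. Every alarm collects more than $CL$, so
\[
2c_0LN\le c_0(LN+\lambda^4LU),
\]
that is, $N\le\lambda^4U$. This holds for every finite prefix, so the loop in Algorithm~1 terminates. Each slot thus ends with particle loads at most $CL$. The mass moved is at most the cost, which is $O(\lambda^4LU)$. Dividing by $L$ gives the bounds for jobs.
\end{proof}

\section{Integral Load Balancing via Degree Splitting}\label{sec:round}

In this section, we round the fractional assignment. We represent each job by $\Theta(\lambda)$ random tokens and then halve the number of tokens repeatedly. Each halving is an instance of directed degree splitting, for which we use the following lemma. It is proved in Appendix~\ref{app:split} by a standard resampling argument.

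\begin{lemma}\label{lem:split}
Let $\Delta$ exceed a sufficiently large constant. Fix a sequence of $U'$ edge insertions and deletions in an initially empty multigraph, with loops allowed, whose degrees never exceed $\Delta$. A randomized online algorithm maintains an orientation with out-degrees at most $\Delta/2+\Delta^{2/3}$ and flips $O(U')$ edges in expectation.
\end{lemma}

\begin{theorem}\label{thm:basicint}
In the basic case, a randomized online algorithm maintains an assignment with loads $O(1)$ and makes $\poly(\lambda)\cdot U$ moves in expectation.
\end{theorem}
\begin{proof}
Let $x_t(j)$ be the distribution of job $j$ at the end of slot $t$ in Theorem~\ref{thm:basicfrac}. It depends only on the update sequence. Choose $D=2^k\in[\lambda,2\lambda)$, and put $\Delta_k=C'D$ for a sufficiently large constant $C'\ge6C$.

\paragraph{Sampling}
Give each job $D$ independent tokens. In slot $t$, each is placed on a machine with distribution $x_t(j)$. We couple consecutive slots optimally, so a token moves with probability equal to the total variation distance between $x_{t-1}(j)$ and $x_t(j)$. The expected number of placements, counting creations and moves, is $O(D\lambda^4U)$.

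If a token is placed on a machine that holds at least $\Delta_k$ other tokens at the end of that slot, we \emph{park} its job until it departs. Tokens of parked jobs are still simulated and counted in this test, so all tokens remain independent. The expected number on a machine is at most $CD$. By a Chernoff bound, each placement therefore causes parking with probability at most $2^{-\Delta_k}\le1/\ell$.

We assign the parked jobs separately, with loads at most $2$. By Lemma~\ref{lem:paths}, each can be inserted along an augmenting path of length at most $\ell$, and departures need no moves. Parked jobs thus cause $O(D\lambda^4U)$ moves in expectation.

The unparked jobs have at most $\Delta_k$ tokens on any machine. Indeed, the last of these tokens to be placed passed the test while all the others were there.

\paragraph{Halving}
For $r=k,\dots,1$, suppose that each unparked job has $2^r$ numbered tokens and that each machine holds at most $\Delta_r$ of them. Pair the tokens of each job by their numbers, and regard each pair as an edge between two machines. Orient this multigraph by Lemma~\ref{lem:split}, and keep the token at the tail of each edge. Each job now has $2^{r-1}$ tokens, and each machine holds at most
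\[
\Delta_{r-1}=\frac{\Delta_r}{2}\bigl(1+2\Delta_r^{-1/3}\bigr).
\]
Assign each job to the machine of its last token. Since $\Delta_r\ge C'2^r$, the resulting loads are at most
\[
\Delta_0\le C'\prod_{r\ge1}\bigl(1+2(C'2^r)^{-1/3}\bigr)=O(1).
\]

A changed token causes one edge deletion and one insertion. In each slot we process deletions first, so the degree bounds always hold. Each level of the recursion uses its own coins, and its update sequence is independent of them. Each update or flip at a level changes at most one kept token. Thus the expected number of changes grows by a constant factor per level, and unparked jobs move $2^{O(k)}D\lambda^4U=\poly(\lambda)\cdot U$ times in expectation.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:frac}]
Suppose first that $\OPT\le1$ at all times. Choose $\ell=O(\log n)$ with $2^\ell>2n$. After every $n$ updates, restart the algorithm for the basic case and insert the present jobs into it. Each run sees at most $2n$ updates, and the restarts increase the recourse by only a constant factor.

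Next suppose that $\OPT\le a$ at all times, for a known integer $a$. Split every machine into $a$ copies, and permit a job on all copies of its machines. This reduces to the previous case and gives loads $O(a)$.

Finally, Lemma~\ref{lem:layers} in Appendix~\ref{app:layers} replaces the known bound $a$ by the current $\OPT$, at a constant-factor loss. Since $\lambda=O(\log\log n)$, the claims follow from Theorems~\ref{thm:basicint} and~\ref{thm:basicfrac}.
\end{proof}

\section{A Lower Bound via Shared Inspections}\label{sec:lower}

In this section, we prove Theorem~\ref{thm:lower}. An \emph{inspection} is a pair of a machine and a moment between updates. A \emph{period} of a job is an interval of its life in which each of its permitted machines is inspected.

\begin{lemma}\label{lem:inspect}
Suppose that there are $N$ inspections and $J$ jobs, and that each job has $r-1$ disjoint periods. Then any sequence of fractional assignments with loads at most $c$ makes at least $(r-1)J-cN$ moves.
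\end{lemma}
\begin{proof}
Fix a job and one of its periods. Let $y_i$ be its minimum mass on machine $i$ during the period. The job moves at least $1-\sum_iy_i$ mass in the period, and the inspections of the period see at least $\sum_iy_i$ of its mass. Sum over all jobs and periods, and note that each inspection sees total mass at most $c$.
\end{proof}

We first build an instance with many periods, in which all inspections are few except for a final run on each machine. We then let many copies of the instance share these runs.

\subsection{The Small Instance}

Fix $r\ge2$ and put $k=4c+1$. Number the nonempty strings over $\mathbb Z_k$ of length at most $r+1$ by $1,\dots,Z$, in the post-order of their prefix tree. Thus $Z\le k^{r+2}$. If $w$ has number $z$, let $g(w)=4^z$, and put $G=4^Z$. Time consists of \emph{ticks} $0,\dots,5G$.

There is a machine $(\mu,b)$ for each integer $\mu\in(G,5G]$ and each $b\in\mathbb Z_k^{r+1}$ whose digits sum to zero. There is a job $(o,d)$ for each integer $o\in(G,3G]$ and each $d\in\mathbb Z_k^{r+1}$ whose digits do not sum to zero. This gives $4Gk^r$ machines and $8cGk^r$ jobs, so there are $2c$ jobs per machine.

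For a job $(o,d)$, define
\[
g_m=g(d_1\cdots d_m),\qquad \mu_m=o+g_1+\dots+g_m,\qquad \tau_m=\mu_m-g_{m+1},
\]
with $\mu_0=o$. Since $g_{m+1}\le g_m/4$, we have $1\le\tau_0<\dots<\tau_r<\mu_r\le5G$. The job is present at the ticks in $[\tau_0,\tau_r)$. It has $r$ permitted machines. The $m$-th is $(\mu_m,b)$, where $b$ is obtained by changing the $m$-th digit of $d$ to make the sum zero.

\begin{lemma}\label{lem:host}
Assign each job to its $m$-th machine during $[\tau_{m-1},\tau_m)$. Then all loads are at most $1$, and machine $(\mu,b)$ is used only at ticks strictly between $0$ and $\mu$.
\end{lemma}
\begin{proof}
If a job uses $(\mu,b)$ as its $m$-th machine, it does so at the ticks $s\ge1$ with
\[
g_{m+1}<\mu-s\le2g_m.
\]
This proves the second claim. Given the machine, the job is determined by $w=d_1\cdots d_m$. This string agrees with a prefix of $b$ except in its last digit. So the strings $w$ and $w'$ of two such jobs are not prefixes of one another. Suppose that $w$ comes first in post-order. Then it also precedes every extension $w''$ of $w'$, and $g(w'')\ge4g(w)$. The two ranges of $\mu-s$ are therefore disjoint.
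\end{proof}

Give machine $(\mu,b)$ an \emph{early} inspection at tick $\mu-g(b_1\cdots b_m)/2$ for each $1\le m<r$. Give it a \emph{late} inspection at every tick from $\mu$ to $5G$.

\begin{lemma}\label{lem:period}
For each job and each $1\le m<r$, the ticks in $(\mu_{m-1},\mu_m]$ form a period.
\end{lemma}
\begin{proof}
These ticks lie in $[\tau_0,\tau_r)$. Consider the $m'$-th machine of the job. If $m'\le m$, it has a late inspection at $\mu_m$. If $m'>m$, its first $m$ digits agree with $d$, so it has an early inspection at
\[
\mu_{m'}-g_m/2=\mu_m+(g_{m+1}+\dots+g_{m'})-g_m/2.
\]
The sum in parentheses is at most $g_m/3$, so this tick lies in $(\mu_m-g_m,\mu_m]$.
\end{proof}

\subsection{Sharing the Late Inspections}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $H=5G$, and take the complete $H$-ary tree of height $H$. We finish its nodes one by one in post-order. The \emph{clock} of a leaf is the height of its lowest unfinished ancestor, counting the leaf itself. Each clock passes through $0,1,\dots,H$. Just before a node of height $s$ is finished, all leaves below it have clock $s$. Call this the \emph{moment} of the node.

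Every leaf runs a copy of the small instance on its own clock. When clocks advance, we perform the resulting departures and then the arrivals. For leaf $x$, the inspections of tick $s$ take place at the moment of its ancestor of height $s$. By Lemma~\ref{lem:period}, every job has $r-1$ disjoint periods.

Jobs of different leaves are distinct, but machines are shared. Describe a leaf by the child indices on its path from the root. We identify the copies of machine $(\mu,b)$ whose leaves differ only in the index chosen at height $\mu$. Each resulting machine combines $H$ copies, one below each child of a node of height $\mu$.

Leaves below a finished child of that node have clock at least $\mu$. Leaves below a child that has not been started have clock $0$. So at any time, at most one of the $H$ clocks lies strictly between $0$ and $\mu$. By Lemma~\ref{lem:host}, we have $\OPT\le1$ throughout.

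The $H$ leaves have the same ancestors at heights $\mu$ and above, so their late inspections coincide. The combined machine therefore has at most $H(r-1)+H=Hr$ inspections, which is $r$ per copy. With $J$ jobs in total, there are $N\le rJ/(2c)$ inspections. By Lemma~\ref{lem:inspect}, the $2J$ updates force at least $(r/2-1)J$ moves, or $(r-2)/4$ per update.

Finally, the numbers of jobs and of machines are at most $n_0=H^H\cdot8cGk^r$. We have $\log\log n_0=O(Z)$, and so $\log\log\log n_0\le(r+2)\log k+O(1)$. Thus $n_0\le n$ for some
\[
r=\frac{\log\log\log n}{\log k}-O(1).
\]
If this value is below $2$, the claimed bound is trivial.
\end{proof}

\appendix
\section{Missing Proofs of Section~\ref{sec:round}}

\subsection{Dynamic Directed Degree Splitting}\label{app:split}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
We use resampling~\cite{MT10}; see~\cite{GP26,HMRST26} for more general dynamic versions. A loop contributes $2$ to the degree and $1$ to the out-degree. Give every other edge its own infinite sequence of fair coins, and orient it by the first coin when it is inserted.

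Keep a queue of nodes to be tested. An insertion adds both endpoints. A test \emph{fails} if the node has out-degree above $\Delta/2+\Delta^{2/3}$. In that case, reorient each of its non-loop edges by the next coin, and add the node and its neighbors to the queue. After each update, run tests until the queue is empty. The out-degree bound then holds.

With fresh coins, a node fails with probability at most $p=\exp(-2\Delta^{1/3})$, by Hoeffding's inequality. The first $R$ failures occur among the first $2U'+(\Delta+1)R$ tests. Fix their positions in the sequence of tests. This determines the evolution of the queue up to the $R$-th failure, and hence the coins examined by each failure. These sets of coins are disjoint, because a failure discards all the coins that it examines. So, for $R\ge U'/\Delta$, the probability of at least $R$ failures is at most
\[
\binom{\lfloor2U'+(\Delta+1)R\rfloor}{R}p^R\le\bigl(e(3\Delta+1)p\bigr)^R\le2^{-R}.
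\]
The expected number of failures is thus at most $U'/\Delta+2$, and each flips at most $\Delta$ edges. If $U'>\Delta/2$, this gives at most $5U'$ flips in expectation. Otherwise no test can fail.
\end{proof}

\subsection{Competing with the Current Optimum}\label{app:layers}

The following doubling argument is in the spirit of Westbrook's~\cite{Wes00}.

\begin{lemma}\label{lem:layers}
Suppose that for each integer $a\ge1$, some online algorithm keeps loads $O(a)$ with recourse $f\ge1$ whenever $\OPT\le a$ at all times. Then there is an $O(1)$-competitive online algorithm with recourse $O(f)$. The reduction is deterministic, and it also applies to expected recourse and to fractional assignments.
\end{lemma}
\begin{proof}
Divide the jobs into layers $0,1,2,\dots$, where the jobs of layer $q$ can be assigned with loads at most $2^q$. Layer $q$ runs the algorithm for $a=2^q$. A job enters the lowest layer that remains feasible with it.

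After each update that leaves some job present, let $q^*$ be the smallest integer with $2^{q^*}\ge4\OPT$. \emph{Flush} all layers above $q^*$: remove their jobs, and then insert these jobs again. They enter layers at most $q^*$. So the total load is $O(2^{q^*})=O(\OPT)$. The updates seen by the layers depend only on the input, and it remains to bound the number of reinsertions.

Suppose that layer $q+1$ is flushed while holding a set $X$ of jobs. Each $j\in X$ was refused by layer $q$ after the previous flush of layer $q+1$. Take a feasible assignment of layer $q$ at that time, and let $S_j$ be the machines reachable from $j$ by alternating paths. The set $S_j$ contains all permitted machines of $j$. Each of its machines held $2^q$ jobs, and all permitted machines of those jobs lie in $S_j$.

Let $S=\bigcup_{j\in X}S_j$, and go through the sets $S_j$ in any order. From each, collect the jobs that were held by machines outside the earlier sets. These jobs are distinct, since a job collected earlier has no permitted machine outside the earlier sets. We obtain $2^q|S|$ jobs whose permitted machines all lie in $S$.

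At most $\OPT\cdot|S|\le2^q|S|/4$ present jobs have all their permitted machines in $S$. Hence $|X|\le2^q|S|/4$, and at least $3|X|$ of the collected jobs have departed. A flush of layer $q$ always comes with a flush of layer $q+1$. So these jobs departed from layer $q$, after the previous flush of layer $q+1$. Each departure is therefore counted for at most one flush of one layer, and there are at most $U/3$ reinsertions in $U$ updates.
\end{proof}

\end{document}
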